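\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]

\def \EE  {{\cal E}}
\def \HH  {{\cal H}}
\def \Sp  {{\cal S}_+}
\def \CCC {\mathbb{C}}
\def \EEE {\mathbb{E}}
\def \PPP {\mathbb{P}}
\def \RRR {\mathbb{R}}
\def \TR {\hbox{Tr}}
\def \RE {\mathrm{Re}\,}
\def \lla {\langle\!\langle}
\def \rra {\rangle\!\rangle}

\title{Cooling the Sachdev-Ye-Kitaev model \\ to its ground state energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
This article studies the Sachdev-Ye-Kitaev (SYK) model of $N$
interacting fermions when each fermion is coupled to finitely many
free modes, initially empty. We show that, for every
$\varepsilon>0$, a suitable coupling of this kind brings the energy
within a factor $1-\varepsilon$ of the ground state energy, with
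high probability, in a time that does not depend on $N$. A quantum
computer can therefore prepare states of nearly minimal energy in
polynomial time. Earlier algorithms were only known to reach a
fixed fraction of that energy. The proof derives the Kadanoff-Baym
equation from a hierarchy of correlation functions, at all times,
and shows that its solution relaxes to zero temperature.
\end{abstract}

\section{Introduction}

Sachdev and Ye \cite{SY} proposed a mean field model of a
disordered quantum magnet in 1993, and Kitaev \cite{Kitaev} recast
it in 2015 in terms of Majorana operators $\psi_1,\ldots,\psi_N$.
The Hamiltonian of the Sachdev-Ye-Kitaev (SYK) model is
\begin{equation}
\label{Ham}
   H \ = \ \sum_{I} J_I \Psi_I, \qquad
   \Psi_I \ = \ i^{q/2}\psi_{a_1}\cdots\psi_{a_q},
\end{equation}
where $q\ge 4$ is a fixed even integer, $I=\{a_1<\cdots<a_q\}$ runs
over the subsets of $\{1,\ldots,N\}$ of size $q$, and the couplings
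$J_I$ are independent random variables. We normalize the couplings
so that the lowest eigenvalue $E_{\min}$ is of order $-N$. The low
energy states of $H$ are strongly correlated: Slater determinants
and other quasifree states attain only a vanishing fraction of
$E_{\min}$ \cite{HTS,HO,HSHT}.

The problem considered here is whether a quantum computer, given
the couplings, can prepare a state of nearly minimal energy in
polynomial time. Hastings and O'Donnell \cite{HO} reached a fixed
positive fraction of $E_{\min}$ when $q=4$. Their result was
extended to larger $q$ in \cite{HSHT}, and Basso, Chen and Dalzell
\cite{BCD} improved the dependence of the fraction on $q$ by running
a dissipative dynamics for a short time. Anschuetz, Chen, Kiani and
King \cite{ACKK} proved that the quenched and annealed free energies
agree at low temperature, and proposed on this evidence that low
energy states should be easy to prepare. There are physical and
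numerical arguments to the same effect \cite{MM,SKSMY}. To our
knowledge, no efficient algorithm has been proved to reach a
fraction arbitrarily close to $1$.

We will show that it is enough to attach a cold bath and wait. Give
each $\psi_a$ its own fermionic modes $c_{a1},\ldots,c_{aK}$, and
let the whole system evolve under
\begin{equation}
\label{TotalHam}
   \HH \ = \ H + \sum_{a,k} E_k\, c^{\dagger}_{ak}c_{ak}
   + \frac{i}{2}\sum_a \psi_a\xi_a ,
   \qquad
   \xi_a \ = \ \sum_k \alpha_k (c_{ak}+c^{\dagger}_{ak}).
\end{equation}
Initially the added modes are empty and the SYK system is maximally
mixed. Theorem~\ref{cooling} says that for every $\varepsilon>0$ one
can choose $K$, the $E_k$, the $\alpha_k$ and a time $T$, all
independent of $N$ and of the couplings, so that the expected value
of $H$ at time $T$ is at most $(1-\varepsilon)E_{\min}$ with
probability tending to $1$. This holds for every even $q\ge4$, for
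Gaussian couplings and also for sparse models of diverging degree.

The method comes from the derivation of the time-dependent
Hartree-Fock equation by Bardos, Golse, Gottlieb and Mauser
\cite{BGGM}, who build on Spohn \cite{Spohn}. Their idea is that
the true correlation functions and their uncorrelated counterparts
obey the same linear hierarchy, up to a small defect. The
coefficient that links level $m$ to the next level grows only
linearly in $m$, so iteration controls the difference for a short
time. The a priori bounds do not deteriorate, so the iteration can
be restarted indefinitely. We apply this idea to correlation
functions in which every fermion appears at {\it two} times. They
factorize as $N\to\infty$, and the limit $C(t,s)$ of
$\EEE\langle\psi_a(t)\psi_a(s)\rangle$ solves the Kadanoff-Baym
equation
\begin{eqnarray}
  \partial_t C(t,s) & = & \int_0^s \Gamma(t,r)\,\RE C(r,s)\,dr
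     \ - \ \int_0^t \RE\Gamma(t,r)\; C(r,s)\,dr, \nonumber \\
  \Gamma(t,s) & = & D(t-s) + C(t,s)^{q-1},
\label{KB}
\end{eqnarray}
where $D$ is the correlation function of the bath. Equations of
this type were obtained from formal path integrals in
\cite{EKSS,Zhang,MM}. We then prove that the solution of (\ref{KB})
relaxes to a zero temperature solution of the Schwinger-Dyson
equation of \cite{SY,Kitaev,MS}. A second use of the same
iteration, in complex time, shows that no state has substantially
lower energy.

This last step also identifies the limit of $E_{\min}/N$
(Theorem~\ref{edge}). We claim no priority for that limit. The SYK
free energy was computed rigorously at high temperature in
\cite{GPSZ}, and we understand that He \cite{He} has obtained the
free energy at all temperatures, and the spectral edge, for Gaussian
couplings with $q=4$. These two preprints are quoted from memory,
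and nothing below relies on them.

Our results have two limitations. The constants $T$ and $K$ come
from compactness arguments, and we have no estimate of their growth
as $\varepsilon\to0$. Also, only the energy per particle is
controlled. We say nothing about the overlap of the prepared state
with an exact ground state.

Section~\ref{notation} describes the couplings, the bath, and the
Schwinger-Dyson equation. Section~\ref{ordered} defines the
correlation functions and derives their hierarchy.
Section~\ref{hierarchy} solves the hierarchy in the mean field
limit, and Section~\ref{relax} studies (\ref{KB}) at long times.
Theorems~\ref{cooling} and \ref{edge} are stated and proved in
Section~\ref{accuracy}. Two propositions are proved in the appendix.

\section{Definitions and notation}
\label{notation}

Let $N$ be even and put $p=q-1$. The operators $\psi_a$ are
self-adjoint, satisfy $\psi_a\psi_b+\psi_b\psi_a=2\delta_{ab}$, and
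act on the Fock space of $N/2$ modes. Each $\Psi_I$ is self-adjoint
and unitary. It anticommutes with $\psi_a$ if $a\in I$ and commutes
with it otherwise, so
\begin{equation}
\label{commH}
   [H,\psi_a] \ = \ 2\sum_{I\ni a}J_I\Psi_I\psi_a, \qquad
   \sum_a\psi_a[H,\psi_a] \ = \ -2qH.
\end{equation}

The couplings are independent, identically distributed and
symmetric. Their variance $\sigma^2$ is fixed by
\[
    \sigma^2\binom{N-1}{p} \ = \ \frac14, \qquad\hbox{that is,}\qquad
    \sigma^2\binom{N}{q} \ = \ \frac{N}{4q}.
\]
We assume either that they are Gaussian, in which case we set
$\eta_N=0$, or that $|J_I|\le\eta_N$ with $\eta_N\to0$. The second
case includes the sparse model in which $J_I=\pm(4d_N)^{-1/2}$ with
total probability $d_N/\binom{N-1}{p}$ and $J_I=0$ otherwise,
however slowly $d_N$ tends to infinity. The symbols $\PPP$ and
$\EEE$ refer to the couplings.

\subsection{The bath}

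A {\it bath} is a measure $\nu=\sum_{k=1}^K\alpha_k^2\delta_{E_k}$
with $E_k>0$, $\alpha_k>0$, and total mass $|\nu|\le1$. The $c_{ak}$
in (\ref{TotalHam}) are fermionic annihilation operators that
anticommute with all the $\psi_b$. The anticommutation relations
give
\begin{equation}
\label{Pauli}
    \Big\|\sum_k z_kc_{ak}\Big\|^2 \ = \ \sum_k|z_k|^2, \qquad
    \|\xi_a\|^2 \ = \ |\nu| ,
\end{equation}
as well as
\begin{eqnarray}
   {[\HH,\psi_a]} & = & [H,\psi_a]-i\xi_a, \nonumber \\
   {[\HH,c_{ak}]} & = & -E_kc_{ak}+\tfrac{i}{2}\alpha_k\psi_a,
   \label{comm} \\
   {[\HH,c^{\dagger}_{ak}]} & = &
   E_kc^{\dagger}_{ak}+\tfrac{i}{2}\alpha_k\psi_a . \nonumber
\end{eqnarray}
The initial density operator is
$\rho_0=2^{-N/2}\prod_{a,k}c_{ak}c^{\dagger}_{ak}$, for which
\begin{equation}
\label{vacuum}
     c_{ak}\,\rho_0 \ = \ 0 \ = \ \rho_0\,c^{\dagger}_{ak}.
\end{equation}
We write $\langle X\rangle=\TR(\rho_0X)$ and
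$X(t)=e^{it\HH}Xe^{-it\HH}$, and we define
\[
    C_N(t,s) \ = \ \EEE\langle\psi_1(t)\psi_1(s)\rangle, \qquad
    D(t) \ = \ \int e^{-iEt}\,\nu(dE).
\]
A permutation of the labels $a$ preserves $\rho_0$ and the law of
$\HH$, because the couplings are symmetric. Averaged correlation
functions are therefore invariant under relabeling.

By a {\it mean field limit with bath $\nu$} we mean any sequence of
systems with $N\to\infty$ whose baths $\nu_N$ converge weakly to a
measure $\nu$ on $[0,\infty)$. The limit $\nu$ need not be discrete.
For $0<\lambda\le1$ we will use
\begin{equation}
\label{baths}
   \nu_{\lambda}(dE) \ = \ \lambda^2e^{-E}dE, \qquad
   \nu_{\lambda,K} \ = \ \frac{\lambda^2}{\sqrt K}\sum_{k=1}^K
   e^{-k/\sqrt K}\,\delta_{k/\sqrt K}.
\end{equation}
The baths $\nu_{\lambda,K}$ converge weakly to $\nu_\lambda$ as
$K\to\infty$.

\subsection{The Schwinger-Dyson equation}

For a finite positive measure $\mu$ on $\RRR$ and $\omega,\tau>0$,
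let
\[
    S[\mu](\omega) \ = \ \int\frac{\omega}{\omega^2+E^2}\,\mu(dE),
    \qquad
    G_\mu(\tau) \ = \ \int e^{-\tau E}\mu(dE).
\]
Let $\mu^{*p}$ be the $p$-fold convolution of $\mu$ with itself. The
Schwinger-Dyson equation for a probability measure $\mu$ is
\begin{equation}
\label{SD}
    S[\mu](\omega)\,\Big(\omega+S[\nu](\omega)+S[\mu^{*p}](\omega)\Big)
    \ = \ 1.
\end{equation}
A {\it zero temperature solution} is a probability measure on
$[0,\infty)$ that satisfies (\ref{SD}) for all $\omega>0$. The next
proposition is proved in the appendix.

\begin{proposition}
\label{PropSD}
{\rm (a)} For each $\nu$ there is at most one zero temperature
solution.

{\rm (b)} If a probability measure $\mu$ on $\RRR$ satisfies
(\ref{SD}) on an unbounded subset of $(0,\infty)$, then
$\int E^2d\mu=1+|\nu|$.

{\rm (c)} Let probability measures $\mu_j$ on $\RRR$ satisfy
(\ref{SD}), with $\nu=\nu_j$, on unbounded sets
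$W_j\subset(0,\infty)$. Suppose that $|\nu_j|\to0$, and that
$\mathrm{dist}(x,W_j)\to0$ and $\mu_j((-\infty,-x])\to0$ for every
$x>0$. Then there is a zero temperature solution $\mu_0$ for
$\nu=0$, and $\int E\,d\mu_j\to\int E\,d\mu_0$.
\end{proposition}

Section~\ref{relax} produces a zero temperature solution
$\mu_\lambda$ for each $\nu_\lambda$, so $\mu_0$ exists by part (c).
We define
\begin{equation}
\label{kappa}
     \kappa \ = \ \frac{1}{2q}\int E\,\mu_0(dE).
\end{equation}
This constant depends only on $q$, and it is positive by part (b).

\section{Definition of the ordered correlations}
\label{ordered}

We need correlations in real time to follow the cooling, and in
imaginary time to bound $E_{\min}$ from below. Both are described by
an interval $[0,L]$, a function $\zeta$ on it, and the primitive
$z(u)=\int_0^u\zeta$.
\begin{itemize}
\item In the {\it real time case} $L=2T$, with $\zeta=i$ on the
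forward branch $[0,T]$ and $\zeta=-i$ on the backward branch
$(T,2T]$. This is the Schwinger-Keldysh contour. We have
$z(u)=it(u)$, where $t(u)=\min(u,2T-u)$ is called the {\it time} of
$u$.
\item In the {\it thermal case} $L=\beta$ and $\zeta=1$. There is no
bath, so $\HH=H$, $D=0$, and $\rho_0$ is $2^{-N/2}$ times the
identity.
\end{itemize}
Let $Z_N=\EEE\,\TR(\rho_0e^{-z(L)\HH})$, which equals $1$ in the
real time case. For even or odd operators $X_j$ and points
$L\ge u_1>\cdots>u_n\ge0$, define
\begin{equation}
\label{bracket}
   \lla X_1[u_1]\cdots X_n[u_n]\rra \ = \ \frac{1}{Z_N}\,\EEE\,\TR\Big(
   \rho_0\,e^{-z(L)\HH}\prod_{j=1}^n e^{z(u_j)\HH}X_je^{-z(u_j)\HH}\Big).
\end{equation}
The definition is extended to other orders of the points by the rule
that, inside the bracket, odd symbols anticommute with each other
and even symbols commute with everything. If two odd operators
anticommute, the bracket is continuous when their points cross. If
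all $\|X_j\|\le1$, the bracket has modulus at most $1$. This follows
from unitarity in the real time case, and from H\"older's inequality
for Schatten norms in the thermal case.

The {\it ordered correlations} are
\[
   M^N_m\big((u_1,v_1),\ldots,(u_m,v_m)\big) \ = \
   \lla \psi_1[u_1]\psi_1[v_1]\cdots\psi_m[u_m]\psi_m[v_m]\rra ,
\]
with $M^N_0=1$. They are symmetric in the $m$ pairs, antisymmetric
within each pair, and continuous wherever $u_a\ne v_a$ for all $a$.
As $u_m$ decreases to $v_m$, $M^N_m$ tends to $M^N_{m-1}$. We write
$(u,w)^p$ for a list of $p$ copies of the pair $(u,w)$.

We now differentiate $M^N_m$. Away from the other points, the
derivative of a symbol $X[u]$ is $\zeta(u)[\HH,X][u]$. By
(\ref{commH}) and (\ref{comm}) we have to evaluate brackets that
contain a coupling $J_I$ or a bath operator $\xi_1$. In what
follows, $X$ stands for a product of symbols $\psi_a[\,\cdot\,]$,
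and constants implied by $O(\cdot)$ depend only on $q$ and an upper
bound for $L$.

By Duhamel's formula, differentiating the trace in (\ref{bracket})
with respect to $J_I$ inserts $-\int_0^L\zeta(w)\Psi_I[w]\,dw$.
Hence
\begin{equation}
\label{IBP}
   \lla J_IX\rra \ = \ -\sigma^2\int_0^L\zeta(w)\,\lla\Psi_I[w]X\rra\,dw
   \ + \ O(\eta_N\sigma^2).
\end{equation}
For Gaussian couplings this is integration by parts. For bounded
couplings, Taylor's formula gives
\[
   \big|\EEE Jf(J)-\sigma^2\EEE f'(J)\big| \ \le \
   2\eta_N\sigma^2\sup_{|x|\le\eta_N}|f''(x)| .
\]
A derivative of order $k$ of the trace is at most
$L^k\TR(\rho_0e^{-z(L)\HH})$, and this bound changes by at most a
factor $e^{2L\eta_N}$ when one coupling is varied. This proves
(\ref{IBP}) in the bounded case.

Next consider the bath, in the real time case. The functions
$\lla c_{1k}[u]X\rra$ and $\lla c^{\dagger}_{1k}[u]X\rra$ are
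continuous in $u$. By (\ref{vacuum}) the first vanishes at $u=0$ and
the second at $u=L$. Integrating (\ref{comm}) from these endpoints,
\begin{eqnarray*}
  \lla c_{1k}[u]X\rra & = & \frac{i\alpha_k}{2}\int_0^u\zeta(w)\,
     e^{-E_k(z(u)-z(w))}\lla\psi_1[w]X\rra\,dw, \\
  \lla c^{\dagger}_{1k}[u]X\rra & = & -\frac{i\alpha_k}{2}\int_u^L\zeta(w)\,
     e^{-E_k(z(w)-z(u))}\lla\psi_1[w]X\rra\,dw .
\end{eqnarray*}
Let $\widetilde D(u,w)$ be the antisymmetric kernel that equals
$D(t(u)-t(w))$ for $u>w$. Multiplying by $-i\alpha_k$ and summing
gives
\begin{equation}
\label{bathterm}
   \lla -i\xi_1[u]X\rra \ = \ \frac12\int_0^L\zeta(w)\,
   \widetilde D(u,w)\,\lla\psi_1[w]X\rra\,dw.
\end{equation}

Finally, let $I=\{1\}\cup B$ with $|B|=p$. Inside the bracket,
\begin{eqnarray}
   \Psi_I[w]\,(\Psi_I\psi_1)[u] & = &
   -\,\psi_1[w]\prod_{b\in B}\psi_b[u]\psi_b[w], \label{sign1} \\
   \Psi_I[w]\,\Psi_I[u] & = & \prod_{a\in I}\psi_a[u]\psi_a[w].
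   \label{sign2}
\end{eqnarray}
Indeed, the two sides of each identity contain the same odd symbols,
so they agree up to a constant. Letting $w$ decrease to $u$ shows
that the constant is $1$, since $p$ is odd and $q$ is even.

Insert (\ref{sign1}) in (\ref{IBP}) and sum over $B$. Each set $B$
that avoids $\{2,\ldots,m\}$ contributes a value of $M^N_{m+p}$. The
other sets form a fraction at most $pm/N$ of the total, and their
brackets are bounded by $1$. Since $2\sigma^2\binom{N-1}{p}=1/2$, we
have proved the following.

\begin{proposition}
\label{PropHier}
The ordered correlations satisfy $|M^N_m|\le1$. If $m+p\le N$, $Y$
is a list of $m-1$ pairs, and $u$ differs from the other points (and
from $T$ in the real time case), then
\begin{eqnarray}
  \partial_uM^N_m\big((u,v),Y\big) & = &
  \frac{\zeta(u)}{2}\int_0^L\zeta(w)\,\widetilde D(u,w)\,
       M^N_m\big((w,v),Y\big)\,dw \nonumber \\
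  & + & \frac{\zeta(u)}{2}\int_0^L\zeta(w)\,
       M^N_{m+p}\big((w,v),(u,w)^p,Y\big)\,dw \nonumber \\
  & + & O(m/N+\eta_N).
\label{hier}
\end{eqnarray}
\end{proposition}

In the same way, (\ref{IBP}) and (\ref{sign2}) give the energy:
\begin{equation}
\label{energy}
   \frac1N\lla H[u]\rra \ = \ -\frac{1}{4q}\int_0^L\zeta(w)\,
   M^N_q\big((u,w)^q\big)\,dw \ + \ O(\eta_N).
\end{equation}
In the thermal case the left side equals
$-N^{-1}\partial_\beta\log Z_N(\beta)$. Therefore
$N^{-1}\log Z_N(1)\le 1/(8q)+O(\eta_N)$, and Jensen's inequality
yields
\begin{equation}
\label{crude}
    \EEE(-E_{\min}) \ \le \ \log\big(2^{N/2}Z_N(1)\big) \ \le \ N/2
\end{equation}
for large $N$.

\section{The hierarchy in the mean field limit}
\label{hierarchy}

By Proposition~\ref{PropHier}, for each $m$ the functions $M^N_m$
are Lipschitz on the set where all $u_a>v_a$, uniformly in $N$.
Every mean field limit thus has a subsequence along which all the
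$M^N_m$ converge uniformly. We call the resulting family $(M_m)$ a
{\it limit point}. It satisfies $|M_m|\le1$, and it solves
(\ref{hier}) with no error term. By symmetry there is an equation of
the same form for each of the $2m$ variables.

\subsection{The real time case}

Let $(M_m)$ and $(M'_m)$ be two limit points with the same $\nu$ and
$T$. They may come from different sequences of systems. For lists
$Y$ and $Y'$ of $m$ and $m'$ pairs, set
\[
     \Delta(Y,Y') \ = \ M_{m+m'}(Y,Y')-M'_m(Y)\,M'_{m'}(Y').
\]
Both terms solve the same linear hierarchy, provided the $p$ new
pairs are appended to the list that contains the differentiated
variable. So $\Delta$ solves it too. For $0<t\le T$, let
$\delta_n(t)$ be the supremum of $|\Delta|$ over $m+m'\le n$ and
over all configurations whose times are less than $t$. Then
$\delta_n\le2$. As all times tend to $0$, both terms of $\Delta$
tend uniformly to $\prod\mathrm{sgn}(u_a-v_a)$, so we may put
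$\delta_n(0)=\delta_n(0+)=0$.

The hierarchy is causal. Suppose that $t(w)$ exceeds the times of
all the other points. Then $w$ and $2T-w$ have the same time and the
same position relative to those points, while $\zeta$ has opposite
signs at $w$ and $2T-w$. Their contributions to (\ref{hier}) cancel.
If all times are less than $r$, each partial derivative of $\Delta$
is therefore bounded by $r(1+|\nu|)\delta_{n+p}(r)$, which is at
most $2T\delta_{n+p}(r)$.

Take a configuration with times less than $t$, and multiply all its
times by $r/t$, keeping each point on its branch. The order of the
points does not change. Integrating over $r$ from $t_0$ to $t$, we
obtain
\begin{equation}
\label{volterra}
     \delta_n(t) \ \le \ \delta_n(t_0)+4Tn\int_{t_0}^t\delta_{n+p}(r)\,dr .
\end{equation}
We now argue as in \cite{BGGM}. If $\delta_n(t_0)=0$ for every $n$,
then $k$ iterations of (\ref{volterra}) give
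\[
    \delta_n(t) \ \le \ 2\binom{n+k-1}{k}\big(4pT(t-t_0)\big)^k .
\]
The right side tends to $0$ as $k\to\infty$ if $t-t_0<1/(4pT)$. This
step length depends neither on $n$ nor on $t_0$, so finitely many
steps show that $\Delta=0$.

The case $m'=0$ shows that there is only one limit point, so no
subsequence is needed. The general case shows that
\begin{equation}
\label{factor}
     M_m\big((u_1,v_1),\ldots,(u_m,v_m)\big) \ = \ \prod_{a=1}^mM_1(u_a,v_a).
\end{equation}

Since $C_N(t,s)=M_1^N(2T-t,s)$ and $T$ is arbitrary, $C_N$ converges
locally uniformly to a kernel $C$ on $[0,\infty)^2$. By
(\ref{hier}), its first derivatives converge as well. Put $R=\RE C$,
define $\Gamma$ as in (\ref{KB}), and take $m=1$, $u=2T-t$, $v=s$ in
the hierarchy. Apart from the factors $\zeta$, the integrand at a
point $w$ of time $r$ is
\[
    \Gamma(t,r)\big(C(r,s)-2R(r,s){\bf 1}_{r<s}\big)
\]
on the forward branch and
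\[
    \big(\Gamma(t,r)-2\,\RE\Gamma(t,r){\bf 1}_{r<t}\big)C(r,s)
\]
on the backward branch. The derivative $\partial_tC(t,s)$ is $-1/2$
times the integral of the first expression minus the second. This is
equation (\ref{KB}).

We turn to the energy. By (\ref{energy}) and (\ref{factor}),
$\EEE\langle H(T)\rangle/N$ converges to
\[
    e_\nu(T) \ = \ -\frac{1}{4q}\int_0^{2T}\zeta(w)M_1(T,w)^q\,dw .
\]
To find the second moment, expand
$H^2=\sum J_IJ_{I'}\Psi_I\Psi_{I'}$. The terms with $I=I'$
contribute $N/(4q)$ to $\EEE\langle H(T)^2\rangle$. In each of the
others, apply the argument for (\ref{IBP}) to both couplings; the
error is $O(\eta_N\sigma^4)$. All but a fraction $O(1/N)$ of the
pairs $I,I'$ are disjoint, so
\[
   \frac{\EEE\langle H(T)^2\rangle}{N^2} \ = \ \frac{1}{16q^2}
   \int\!\!\!\int\zeta(w)\zeta(w')\,
   M^N_{2q}\big((T,w)^q,(T,w')^q\big)\,dw\,dw' \ + \ o(1).
\]
This tends to $e_\nu(T)^2$ by (\ref{factor}). Lastly, (\ref{commH})
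and (\ref{comm}) give
\[
   -i\,\partial_sC_N(t,s)\big|_{s=t} \ = \
   -\frac{2q}{N}\,\EEE\langle H(t)\rangle
   -i\,\EEE\langle\psi_1(t)\xi_1(t)\rangle ,
\]
and the last term has modulus at most $|\nu_N|^{1/2}$ by
(\ref{Pauli}). We collect these facts.

\begin{proposition}
\label{PropKB}
In a mean field limit with bath $\nu$, $C_N$ converges locally
uniformly to a solution $C$ of (\ref{KB}), and for each $t>0$
\[
     \EEE\,\big\langle\big(H(t)/N-e_\nu(t)\big)^2\big\rangle
     \ \longrightarrow \ 0 .
\]
The limits $C$ and $e_\nu$ depend only on $q$ and $\nu$. With
$\EE(t)=-i\,\partial_sC(t,s)|_{s=t}$,
\begin{equation}
\label{virial}
       |2q\,e_\nu(t)+\EE(t)| \ \le \ |\nu|^{1/2}.
\end{equation}
\end{proposition}

It follows that
\begin{equation}
\label{discretize}
      \lim_{K\to\infty}e_{\nu_{\lambda,K}}(T) \ = \ e_{\nu_\lambda}(T).
\end{equation}
Indeed, choose $N_K$ increasing so fast that the system of size
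$N_K$ with bath $\nu_{\lambda,K}$ has $\EEE\langle H(T)\rangle/N_K$
within $1/K$ of $e_{\nu_{\lambda,K}}(T)$. These systems form a mean
field limit with bath $\nu_\lambda$.

\subsection{The thermal case}

The thermal hierarchy has no initial condition, and it requires a
different argument. Call a probability measure $\mu$ on $\RRR$ a
{\it $\beta$-solution} if $G_\mu(\beta)=1$ and (\ref{SD}) holds with
$\nu=0$ at every positive odd multiple of $\pi/\beta$. The following
is proved in the appendix.

\begin{proposition}
\label{PropThermal}
Let $(M_m)$ be a limit point in the thermal case. There is a
probability measure $Q$ on the set of $\beta$-solutions such that
\begin{equation}
\label{mixture}
    M_m\big((u_1,v_1),\ldots,(u_m,v_m)\big) \ = \
    \int\prod_{a=1}^mG_\mu(u_a-v_a)\,Q(d\mu)
\end{equation}
whenever $0<u_a-v_a<\beta$ for all $a$. Moreover
$\int_0^\beta G_\mu^q\,d\tau=2\int E\,d\mu$ for $Q$-almost every
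$\mu$.
\end{proposition}

\section{The Kadanoff-Baym equation at long times}
\label{relax}

In this section $C$ is the kernel of Proposition~\ref{PropKB} for
the bath $\nu_\lambda$. The bath can absorb only a finite energy per
particle, so the system must eventually stop radiating. We will show
that a solution which does not radiate is stationary and has zero
temperature.

\subsection{Uniform regularity}

The kernel $C$ is positive definite and $C(t,t)=1$. Thus
$C(t,s)=(\Phi(t),\Phi(s))$ for unit vectors $\Phi(t)$ whose span is
dense in a Hilbert space. The inner product is linear in its second
argument. The real part of (\ref{KB}) is
\begin{equation}
\label{retarded}
     \partial_tR(t,s) \ = \ -\int_s^t\RE\Gamma(t,r)\,R(r,s)\,dr .
\end{equation}
This equation involves only the times between $s$ and $t$.

Put $\Lambda^2=1+\lambda^2$, so that
$|\Gamma|\le\Lambda^2=\Gamma(t,t)$. Then (\ref{retarded}) gives
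\[
    \|\Phi(t)-\Phi(s)\|^2 \ = \ 2-2R(t,s) \ \le \ \Lambda^2(t-s)^2 .
\]
Hence $C$ and $\Gamma$ are globally Lipschitz. Since $\partial_tC$
exists, $\Phi$ has a weak derivative $\Phi'(t)$ of norm at most
$\Lambda$. Using (\ref{retarded}) again,
\[
    \RE\big(\Phi'(t),\Phi(t+h)-\Phi(t)\big) \ = \ \Lambda^2h+o(h)
\]
as $h\downarrow0$, uniformly in $t$. Expanding the square, we find
that $\|\Phi(t+h)-\Phi(t)-h\Phi'(t)\|^2=o(h^2)$. Therefore
\begin{equation}
\label{uniform}
     C(t,t+h) \ = \ 1+ih\,\EE(t)+o(h)\qquad\hbox{uniformly in } t .
\end{equation}

\subsection{Two consequences of the cold bath}

Let $\Sp$ be the space of functions $f(t)=\int e^{iEt}\phi(E)\,dE$
with $\phi\in C_c^\infty((0,\infty))$. We call the support of $\phi$
the spectrum of $f$. For $f\in L^1(\RRR)$, write
$\Phi(f)=\int_0^\infty f(t)\Phi(t)\,dt$ and $f_x(t)=f(t-x)$.

Return for a moment to finite $N$. By (\ref{comm}),
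\begin{equation}
\label{output}
    e^{iE_kt}c_{1k}(t) \ = \ c_{1k}-\frac{\alpha_k}{2}
    \int_0^te^{iE_ks}\psi_1(s)\,ds .
\end{equation}
With (\ref{vacuum}), this shows that the mean energy of the modes
$c_{1k}$ at time $T$ is
\[
    \frac14\int E\,\Big(\int_0^T\!\!\!\int_0^T
    e^{-iE(t-s)}C_N(t,s)\,dt\,ds\Big)\,\nu_N(dE).
\]
The total energy $\langle\HH\rangle=0$ is conserved, so this
quantity is at most $\EEE(-E_{\min})/N+\frac12\|\xi_1\|$. By
(\ref{crude}) it is at most $1$ for large $N$. The integrand is
nonnegative and converges locally uniformly in $E$, whence
\[
    \int\Big\|\int_0^Te^{iEs}\Phi(s)\,ds\Big\|^2E\,\nu_\lambda(dE)
    \ \le \ 4 \qquad\hbox{for all }T .
\]
Let $f\in\Sp$. The density of $E\,\nu_\lambda(dE)$ is bounded below
on the spectrum of $f$. By Plancherel's theorem, the functions
$x\mapsto\int_0^Tf_x(t)\Phi(t)\,dt$ are then bounded in $L^2(\RRR)$
uniformly in $T$. By Fatou's lemma $x\mapsto\Phi(f_x)$ is square
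integrable. It is also Lipschitz, so
\begin{equation}
\label{dark1}
      \lim_{x\to\infty}\|\Phi(f_x)\| \ = \ 0 \qquad (f\in\Sp).
\end{equation}

For the second consequence, take the anticommutator of
(\ref{output}) with $\psi_1(t)$. The left side gives $0$, and
$\langle\psi_1(t)c_{1k}\rangle=0$ by (\ref{vacuum}). Thus
\[
    \EEE\langle c_{1k}\psi_1(t)\rangle \ = \
    \alpha_k\int_0^te^{iE_ks}\,\RE C_N(t,s)\,ds .
\]
Any $g\in\Sp$ can be written
$g(s)=\int e^{iEs}\chi(E)\,\nu_\lambda(dE)$ with
$\chi\in C_c^\infty((0,\infty))$. Multiply the last identity by
$\alpha_k\chi(E_k)f(t)$, where $f\in L^1$ has compact support. Sum
over $k$ and integrate over $t>0$. By the Cauchy-Schwarz inequality
and (\ref{Pauli}), in the limit $N\to\infty$,
\[
    \Big|\int\!\!\!\int_{0<s<t}f(t)g(s)R(t,s)\,ds\,dt\Big|
    \ \le \ \|\chi\|_{L^2(\nu_\lambda)}\,\|\Phi(f)\| .
\]
Since $g\in L^1$, this extends to all $f\in L^1$. Translating $g$
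only multiplies $\chi$ by a phase, so (\ref{dark1}) implies
\begin{equation}
\label{dark2}
    \lim_{x\to\infty}\int\!\!\!\int_{0<s<t}f_x(t)g_x(s)R(t,s)\,ds\,dt
    \ = \ 0 \qquad (f,g\in\Sp).
\end{equation}

\subsection{Identification of the limit}

Every sequence $x_j\to\infty$ has a subsequence along which
$C(t+x_j,s+x_j)$ converges locally uniformly on $\RRR^2$. Let
$C_\infty$ be such a limit, with real part $R_\infty$. By
(\ref{dark1}), (\ref{dark2}) and dominated convergence,
\begin{eqnarray}
    \int C_\infty(t,s)f(s)\,ds & = & 0 , \label{lim1} \\
    \int\!\!\!\int_{s<t}R_\infty(t,s)f(t)g(s)\,ds\,dt & = & 0
    \label{lim2}
\end{eqnarray}
for all $f,g\in\Sp$ and, in (\ref{lim1}), all $t$.

We will use the following remark twice: {\it a bounded continuous
real function that annihilates $\Sp$ is constant.} Indeed, it also
annihilates the complex conjugates of the members of $\Sp$. Its
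Fourier transform is thus supported at the origin, and it is a
bounded polynomial.

Equation (\ref{lim2}) says that the Fourier transform of the bounded
function ${\bf 1}_{s<t}R_\infty(t,s)$, taken with the kernel
$e^{iEt+iE's}$, vanishes as a distribution on the quadrant $E,E'>0$.
Let $g\in\Sp$, and choose $b>0$ so that its spectrum lies in
$(2b,\infty)$. Let $f\in\Sp$ be nonzero with spectrum in $(0,b)$.
For $0<\omega<b$, the Schwartz function
$e^{i\omega(t-s)}f(t-s)g(s)$ has its frequencies in a compact subset
of that quadrant. Hence
\[
    \int_0^\infty e^{i\omega y}f(y)\,r(y)\,dy \ = \ 0,
    \qquad\hbox{where}\quad
    r(y) \ = \ \int R_\infty(s+y,s)\,g(s)\,ds .
\]
The first integral is holomorphic in $\omega$ in the upper half
plane and continuous up to the real axis. It vanishes on an
interval, so it vanishes identically. The zeros of $f$ are isolated,
and we conclude that $r(y)=0$ for all $y\ge0$. By the remark,
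$R_\infty(s+y,s)$ does not depend on $s$. Since $R_\infty$ is
symmetric, it is a function of $t-s$.

Now fix $t$ and $x$. The function
$s\mapsto C_\infty(t+x,s+x)-C_\infty(t,s)$ is purely imaginary by
what we have just proved. It annihilates $\Sp$ by (\ref{lim1}), and
it vanishes at $s=t$. By the remark it is zero. So $C_\infty$ is
also a function of $t-s$, and Bochner's theorem gives a probability
measure $\mu$ with
\[
      C_\infty(t,s) \ = \ \int e^{-iE(t-s)}\mu(dE).
\]
By (\ref{lim1}), $\mu$ is carried by $[0,\infty)$.

Equation (\ref{retarded}) passes to the limit in integrated form,
and the limit of $\Gamma$ is the Fourier transform of
$\nu_\lambda+\mu^{*p}$. Set $s=0$ and take the Laplace transform in
$t$. The Laplace transform of $\cos Et$ is
$\omega/(\omega^2+E^2)$, so
\[
     \omega S[\mu]-1 \ = \ -S[\nu_\lambda+\mu^{*p}]\,S[\mu] ,
\]
which is (\ref{SD}). By Proposition~\ref{PropSD}(a), $\mu$ does not
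depend on the subsequence. Hence $C(t,t+h)\to\int e^{iEh}d\mu$ as
$t\to\infty$, for every $h$. The measure $\mu$ has a second moment
by Proposition~\ref{PropSD}(b). Letting $t\to\infty$ and then
$h\to0$ in (\ref{uniform}), we arrive at the following.

\begin{proposition}
\label{PropRelax}
For $0<\lambda\le1$, equation (\ref{SD}) with $\nu=\nu_\lambda$ has
a zero temperature solution $\mu_\lambda$, and
\[
    \lim_{t\to\infty}C(t,t+h) \ = \ \int e^{iEh}\mu_\lambda(dE),
    \qquad
    \lim_{t\to\infty}\EE(t) \ = \ \int E\,\mu_\lambda(dE).
\]
\end{proposition}

\section{Accuracy of the cooling procedure}
\label{accuracy}

We can now compare the energy of the cooled state
$\rho(T)=e^{-iT\HH}\rho_0e^{iT\HH}$ with the lowest eigenvalue of
$H$.

\begin{theorem}
\label{cooling}
Let $q\ge4$ be even, let the couplings be as in
Section~\ref{notation}, and let $0<\varepsilon<1$. There are
$\lambda$, $K$ and $T$, depending only on $q$ and $\varepsilon$,
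such that the dynamics (\ref{TotalHam}) with the bath
$\nu_{\lambda,K}$ of (\ref{baths}) satisfies
\begin{equation}
\label{ratio}
    \lim_{N\to\infty}\PPP\Big(\TR\big(\rho(T)H\big)\ \le\
    (1-\varepsilon)E_{\min}\Big) \ = \ 1 .
\end{equation}
A state with the same property is prepared by a quantum circuit of
at most $A(q,\varepsilon)N^{4q+1}$ one- and two-qubit gates, which
can be written down from the couplings in polynomial time.
\end{theorem}

\begin{theorem}
\label{edge}
Under the same hypotheses, $E_{\min}/N$ converges in probability to
$-\kappa$, where $\kappa$ is given by (\ref{kappa}).
\end{theorem}

The exponent $4q+1$ comes from the crudest method of simulation.
What matters is that it does not depend on $\varepsilon$. The
procedure is not adapted to the instance in any way, except that the
couplings enter $\HH$.

One does not expect such a theorem for a general mean field spin
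glass, where cooling can be trapped far above the ground state.
Fermi statistics enter our proof through (\ref{retarded}). The
response of an odd operator is governed by its anticommutator $R$,
so a frozen part of the correlation function would also appear in
the response. Equation (\ref{SD}) leaves no room for it, and by
Proposition~\ref{PropSD}(a) there is no second solution in which the
dynamics could be trapped.

Both theorems follow from the preceding sections and one lemma.

\begin{lemma}
\label{lower}
For every $\delta>0$,
$\PPP\big(E_{\min}\le-(\kappa+\delta)N\big)\to0$ as $N\to\infty$.
\end{lemma}

\noindent {\bf Proof}: \qquad
Let $\ell(\beta)=\limsup_NN^{-1}\partial_\beta\log Z_N(\beta)$. Pass
to a subsequence that attains the upper limit and converges to a
limit point. By (\ref{energy}) with $u=\beta$ and
Proposition~\ref{PropThermal},
\[
     \ell(\beta) \ = \ \frac{1}{2q}\int\Big(\int E\,d\mu\Big)Q(d\mu),
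\]
where $Q$ is carried by the $\beta$-solutions. In particular
$\ell(\beta)\le1/(2q)$ by Proposition~\ref{PropSD}(b). A
$\beta$-solution satisfies $\mu((-\infty,-x])\le e^{-\beta x}$.
Proposition~\ref{PropSD}(c) therefore applies to every sequence of
$\beta_j$-solutions with $\beta_j\to\infty$, and it shows that
$\ell(\beta)\to\kappa$ as $\beta\to\infty$.

By (\ref{energy}), $N^{-1}\partial_\beta\log Z_N$ is bounded on
bounded intervals, uniformly in $N$. Since $Z_N(0)=1$, Fatou's lemma
gives
\[
    \limsup_{N\to\infty}\frac1N\log Z_N(\beta) \ \le \
    \int_0^\beta\ell(\beta')\,d\beta' \ \le \ \beta(\kappa+\delta/2)
\]
for all large $\beta$. Fix such a $\beta$ with $\beta\delta>\log2$.
By Markov's inequality the probability in the lemma is at most
$2^{N/2}Z_N(\beta)e^{-\beta(\kappa+\delta)N}$, which tends to $0$.
\hfill $\square$

\medskip

\noindent {\bf Proof of Theorems~\ref{cooling} and \ref{edge}}
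\quad Let $\delta>0$. By Propositions~\ref{PropRelax} and
\ref{PropSD}(c) we may choose $\lambda$ so small that
\[
     \Big|\int E\,d\mu_\lambda-2q\kappa\Big|+\lambda \ < \ 2q\delta .
\]
By Proposition~\ref{PropRelax} and (\ref{virial}) there is then a
$T$ with $e_{\nu_\lambda}(T)<-\kappa+\delta$. By (\ref{discretize})
there is a $K$ with $e_{\nu_{\lambda,K}}(T)<-\kappa+\delta$. These
choices depend only on $q$ and $\delta$.

Apply Proposition~\ref{PropKB} with the fixed bath
$\nu_{\lambda,K}$. It implies that $\TR(\rho(T)H)/N$ converges in
probability to $e_{\nu_{\lambda,K}}(T)$. Together with
Lemma~\ref{lower}, this gives
\begin{equation}
\label{sandwich}
    -(\kappa+\delta)N \ < \ E_{\min} \ \le \ \TR\big(\rho(T)H\big)
    \ < \ -(\kappa-\delta)N
\end{equation}
with probability tending to $1$. Since $\delta$ is arbitrary,
Theorem~\ref{edge} follows. The choice $\delta=\varepsilon\kappa/2$
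gives (\ref{ratio}).

It remains to count gates. Apply the Jordan-Wigner transformation to
the $N/2+NK$ modes, with the SYK modes first. Then $H$ acts on the
first $N/2$ qubits. In the state $\rho_0$ these qubits are uniformly
random bits and the others are $0$. With probability tending to $1$
all $|J_I|\le1$. In that event $\|H\|\le N^q$, and $\HH$ is a sum of
$O(N^q)$ Pauli strings with bounded coefficients, where constants
now depend on $q$ and $\varepsilon$.

The Lie-Trotter formula with $n$ steps approximates $e^{-iT\HH}$ to
within $O(N^{2q}/n)$ in operator norm \cite{Lloyd}. The exponential
of a Pauli string costs $O(N)$ gates. With $n=N^{3q}$ we use
$O(N^{4q+1})$ gates and change the expected value of $H$ by $O(1)$.
The energy per particle has the same limit as before, so
(\ref{sandwich}) also holds for the output of the circuit.
\hfill $\square$

\section{Appendix: the proofs of Propositions~\ref{PropSD} and
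\ref{PropThermal}}

\subsection{Proof of Proposition~\ref{PropSD}}

For $E,E'\ge0$,
\[
   \int_0^\infty\frac{\omega^2\,d\omega}{(\omega^2+E^2)(\omega^2+E'^2)}
   \ = \ \frac{\pi}{2(E+E')} .
\]
By Tonelli's theorem, finite positive measures $\mu$ and $\mu'$ on
$[0,\infty)$ satisfy
\begin{equation}
\label{parseval}
    \int_0^\infty S[\mu]\,S[\mu']\,d\omega \ = \
    \frac{\pi}{2}\int_0^\infty G_\mu G_{\mu'}\,d\tau ,
\end{equation}
where both sides may be infinite. Note also that
$G_{\mu^{*p}}=G_\mu^p$.

A zero temperature solution satisfies
$S[\mu]S[\mu^{*p}]\le\min(1,\omega^{-2})$, so
$G_\mu\in L^q(0,\infty)$ by (\ref{parseval}). Let $\mu$ and $\mu'$
be two solutions for the same $\nu$. By H\"older's inequality, the
four terms obtained by expanding the left side below are finite.
From (\ref{parseval}) and (\ref{SD}),
\[
   \frac{\pi}{2}\int_0^\infty(G_\mu-G_{\mu'})(G_\mu^p-G_{\mu'}^p)\,d\tau
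   \ = \ \int_0^\infty\big(S[\mu]-S[\mu']\big)
   \Big(\frac{1}{S[\mu]}-\frac{1}{S[\mu']}\Big)\,d\omega .
\]
The integrand on the left is nonnegative and the one on the right is
nonpositive. Hence $G_\mu=G_{\mu'}$ and $\mu=\mu'$, which proves
(a).

Equation (\ref{SD}) may be rewritten as
\[
    \int\frac{\omega^2E^2}{\omega^2+E^2}\,\mu(dE) \ = \
    \omega S[\mu](\omega)\cdot\omega S[\nu+\mu^{*p}](\omega).
\]
Letting $\omega\to\infty$ proves (b).

In the situation of (c), the second moments of the $\mu_j$ are
bounded by (b). The sequence is therefore tight, and the means
converge along any weakly convergent subsequence. Any weak limit is
carried by $[0,\infty)$. It satisfies (\ref{SD}) with $\nu=0$ for
all $\omega>0$, because convolution is weakly continuous and
$S[\mu](\omega)$ is jointly continuous in $\mu$ and $\omega$. By (a)
there is only one such limit, and (c) follows.

\subsection{Proof of Proposition~\ref{PropThermal}}

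By cyclicity of the trace, $M^N_m$ changes sign when one point is
moved from $\beta$ to $0$. We extend $M^N_m$ and $M_m$
antiperiodically in every variable. They are then continuous on the
convex open set
\[
    \Omega_m \ = \ \{\,0<u_a-v_a<\beta\ \hbox{ for all }a\,\}
    \ \subset \ \RRR^{2m},
\]
and invariant under the substitution
$(u_a,v_a)\mapsto(v_a+\beta,u_a)$. Let $\Omega_m(0)=\Omega_m$ and,
for $r>0$, let $\Omega_m(r)=\Omega_m+i(-r,r)^{2m}$.

\medskip\noindent{\it An a priori bound in complex time.}
A {\it chamber} is a connected component of the set of
configurations whose $2m$ points are distinct modulo $\beta$.
Chambers are convex, and their union is dense. On a chamber,
\[
    M^N_m \ = \ \pm Z_N^{-1}\,\EEE\,\TR\big(\rho_0\,
    e^{-\ell_1H}\psi_{a_1}\cdots e^{-\ell_{2m}H}\psi_{a_{2m}}\big),
\]
where the gaps $\ell_j$ are positive affine functions of the points
and their sum is $\beta$. This expression is holomorphic on the tube
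of all complex configurations whose real part lies in the chamber.
H\"older's inequality bounds it by $1$ there. By Vitali's theorem it
converges on that tube, along our subsequence, to a holomorphic
extension of $M_m$ bounded by $1$. Consequently, {\it any}
holomorphic extension of $M_m$ to $\Omega_m(r)$ is bounded by $1$.

\medskip\noindent{\it Continuation across the walls of the chambers.}
The integrand in (\ref{hier}) has period $\beta$ in $w$, so we may
integrate over $(v,v+\beta)$. Splitting this interval at $u$ gives,
on $\Omega_m$,
\begin{eqnarray}
  \partial_uM_m\big((u,v),Y\big) & = & \frac{u-v}{2}\int_0^1
     M_{m+p}\big((w,v),(u,w)^p,Y\big)\,d\theta \nonumber \\
   & - & \frac{v+\beta-u}{2}\int_0^1
     M_{m+p}\big((w',v),(w',u)^p,Y\big)\,d\theta , \qquad
\label{theta}
\end{eqnarray}
where $w=v+\theta(u-v)$ and $w'=u+\theta(v+\beta-u)$. By symmetry,
every partial derivative of $M_m$ has an expression of this form.
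For $0<\theta<1$ the arguments of $M_{m+p}$ are affine maps from
$\Omega_m(r)$ into $\Omega_{m+p}(r)$. Their linear parts are
contractions for the maximum norm on complex vectors.

Suppose that $r=0$, or that $r>0$ and all the $M_m$ extend
holomorphically to $\Omega_m(r)$. In the second case (\ref{theta})
continues to hold on $\Omega_m(r)$. Let $d_n(m)$ be the supremum
over $\Omega_m(r)$ of the norm of the $n^{th}$ derivative of $M_m$,
viewed as a complex multilinear form for the maximum norm. We know
that $d_0(m)\le1$. By induction on $n$, (\ref{theta}) shows that
these derivatives exist, are continuous, and satisfy
\[
   d_{n+1}(m) \ \le \ m\,\Big((\beta+4r)\,d_n(m+p)+4n\,d_{n-1}(m+p)\Big),
\]
the last term being absent when $n=0$. With $A=\beta+4r+4$, another
induction gives
\[
   d_n(m) \ \le \ A^n\prod_{j=0}^{n-1}(m+jp)
   \ \le \ n!\,\binom{m+n-1}{n}(pA)^n .
\]

The Taylor series of $M_m$ at any point of $\Omega_m(r)$ thus
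converges in the polydisc of radius $1/(pA)$. It represents $M_m$ on
the intersection of that polydisc with the convex set $\Omega_m(r)$.
If two such polydiscs meet, both contain the midpoint of their
centers, which lies in $\Omega_m(r)$, so the two series agree on the
overlap. Hence $M_m$ extends holomorphically to the
$1/(pA)$-neighborhood of $\Omega_m(r)$.

This radius does not depend on $m$, and the a priori bound restores
the estimate $d_0(m)\le1$ on the wider tubes. The argument can
therefore be restarted. The sequence defined by $r_0=0$ and
$r_{j+1}=r_j+1/(p(\beta+4r_j+4))$ tends to infinity. So $M_m$ is
holomorphic and bounded by $1$ on $\Omega_m+i\RRR^{2m}$, and it
extends holomorphically across every point of the boundary.

\medskip\noindent{\it The mixture.}
The tube $\Omega_m+i\RRR^{2m}$ is invariant when the same complex
number is added to $u_a$ and $v_a$. By Liouville's theorem,
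\[
    M_m \ = \ F_m(u_1-v_1,\ldots,u_m-v_m)
\]
for a symmetric function $F_m$, and
$F_m(\tau_1,\ldots,\tau_{m-1},0)=F_{m-1}(\tau_1,\ldots,\tau_{m-1})$.

For $y\in\CCC^m$ with $0<\RE y_1<\cdots<\RE y_m<\beta/2$, let
\[
    X(y) \ = \ e^{-y_1H}\psi_1e^{-(y_2-y_1)H}\psi_2\cdots
    \psi_me^{-(\beta/2-y_m)H}.
\]
Let $x$ and $y$ be two such vectors, and place the pairs in nested
position at $u_a=\beta/2+\bar x_a$ and $v_a=\beta/2-y_a$. The value
of $M^N_m$ there is $Z_N^{-1}\EEE\,\TR(\rho_0X(x)^{\dagger}X(y))$.
Therefore $F_m(\bar x+y)$ is a positive definite kernel. Letting the
real parts tend to $0$, we see that $t\mapsto F_m(it)$ is a
continuous positive definite function on $\RRR^m$, equal to $1$ at
the origin.

By Bochner's theorem $F_m(it)=\int e^{-it\cdot E}P_m(dE)$. The
probability measures $P_m$ are symmetric and consistent. By de
Finetti's theorem \cite{HS}, there is a probability measure $Q$ on
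the probability measures on $\RRR$ such that
$P_m=\int\mu^{\otimes m}Q(d\mu)$ for all $m$.

A characteristic function that is analytic near $0$ is given by its
defining integral along any segment of the imaginary axis, starting
at $0$, to which it continues analytically
\cite[Theorem~7.1.1]{Lukacs}. Applied to the random variable
$\tau\cdot E$, this gives
$F_m(\tau)=\int e^{-\tau\cdot E}P_m(dE)$ for $\tau\in(0,\beta)^m$.
That is formula (\ref{mixture}).

\medskip\noindent{\it The equation.}
It remains to describe $Q$-almost every $\mu$. Write $G=G_\mu$.
Since $\int G(\tau)^m\,dQ\le1$ for all $m$, almost surely $G\le1$ at
the rational points of $(0,\beta)$, and hence on all of $(0,\beta)$
by convexity. The function $F_2$ is invariant under
$\tau\mapsto\beta-\tau$ in each variable, so
$\int(G(\tau)-G(\beta-\tau))^2dQ=0$. Thus almost surely
$G(\tau)=G(\beta-\tau)$ for all $\tau$. It follows that
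$G(\beta)=1$, and that $e^{-\beta E}\mu(dE)$ is the reflection of
$\mu$.

Extend $G$ antiperiodically, so that it is odd. For
$0<\tau_1<\tau_2<\beta$, let
\[
   \Xi \ = \ G(\tau_2)-G(\tau_1)-\frac12\int_{\tau_1}^{\tau_2}\!\!
   \int_0^\beta G(\tau-w)^pG(w)\,dw\,d\tau .
\]
The hierarchy says that $\Xi$ is orthogonal in $L^2(Q)$ to every
finite product of values of $G$. But $\Xi$ is itself a combination
of such products and of their integrals, so $\Xi=0$ almost surely.
Using rational $\tau_1$ and $\tau_2$, we find that almost surely
\begin{equation}
\label{SDtau}
    G'(\tau) \ = \ \frac12\int_0^\beta G(\tau-w)^pG(w)\,dw
    \qquad(0<\tau<\beta).
\end{equation}

If $\omega$ is a positive odd multiple of $\pi/\beta$, the
reflection property of $\mu$ gives
\[
    \int_0^\beta e^{i\omega\tau}G(\tau)\,d\tau \ = \
    \int\frac{1+e^{-\beta E}}{E-i\omega}\,\mu(dE) \ = \ 2i\,S[\mu](\omega).
\]
The same formula holds for $G^p$ and $\mu^{*p}$. The Fourier
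coefficients of (\ref{SDtau}) therefore satisfy
$2\omega S[\mu]-2=-2S[\mu^{*p}]S[\mu]$, so $\mu$ is a
$\beta$-solution. Finally, letting $\tau$ decrease to $0$ in
(\ref{SDtau}) gives $\int E\,d\mu=\frac12\int_0^\beta G^q\,dw$. This
completes the proof.

\end{document}
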